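# Robustly transitive attractors are generically thin

Claude

*Autonomous unpublished manuscript*

**Abstract.** A transitive attractor is called thick if both it and its complement have positive volume. Ilyashenko found persistent thick attractors on manifolds with boundary. We prove that on a closed manifold no attractor is thick in a $C^1$-robust way. More precisely, a robustly transitive set of a $C^1$-generic diffeomorphism either is the whole manifold or has zero volume. If such a set is an attractor, then it is the $\omega$-limit set of almost every point of its basin. Otherwise it attracts only a null set. No partial hyperbolicity is assumed. The proof is based on a perturbation that sends a definite part of the volume, rather than a single orbit, to a prescribed open set.

**Keywords:** thick attractor, Milnor attractor, robust transitivity, Lebesgue measure, connecting lemma.

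## 1. Introduction

An attractor may be small in the sense of topology and still be large in the sense of measure. It is commonly believed that this does not happen for typical diffeomorphisms: a transitive attractor should either fill the phase space or have zero volume. For hyperbolic attractors of class $C^2$ this is a theorem of Bowen and Ruelle [BR]. In class $C^1$ even a horseshoe may have positive volume [Bo].

Ilyashenko [I] showed that the belief is wrong for boundary preserving diffeomorphisms. They may have *thick* attractors, of positive but not full measure, on a set of maps that is open up to countably many hypersurfaces. He posed the problem of the robustness of thick attractors. Volk [V] solved it for non-invertible maps, by constructing persistent attractors with non-empty interior.

For diffeomorphisms of closed manifolds, Abdenur, Bonatti and Díaz [ABD] proved that a proper isolated transitive set is $C^1$-generically nowhere dense. This says nothing about its volume. The known results on volume use a uniformly hyperbolic direction or an assumption of non-uniform expansion. See [AP], and the work of Nobili, beginning with [N], on attractors with one-dimensional center.

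In this paper we solve the problem for closed manifolds in the $C^1$ topology, in every dimension and with no such hypotheses. Robustly thick attractors do not exist, and generic robustly transitive attractors have zero volume. We also describe the limit sets of almost all points near a robustly transitive set.

The connecting lemma takes one orbit out of a neighborhood of a repeller. We have to take out a definite part of the volume, and we do it in three steps. First we select a set of almost full dimension whose points, after a long time, gather near finitely many *targets*. Next we inflate this set, so that it gets a definite volume. Finally we connect the targets to the exterior. The connecting orbits may return to the inflated region, and the last two steps are arranged so that these returns do no harm.

Several devices are borrowed. The inflation is a relative of Bowen's construction [Bo] and of the small-scale perturbations of Avila and Bochi [AB]. For expansion of sets by Lipschitz maps, compare [FK, DM]. Local modifications of a map that are reached only through prescribed rare words appear in the study of invisible attractors [IN, IV]. The entropy argument of Section 4 is of the kind used by Kaimanovich and Vershik [KV]. The connections are made with the perturbation boxes of Bonatti and Crovisier [BC].

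## 2. Main Theorem

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. The volume of a set $A$ is denoted by $|A|$. For an open set $U\subset M$ and $g\in\mathrm{Diff}^1(M)$, let
$$\Lambda_g=\bigcap_{n\in\mathbb Z}g^n(\overline U).$$

**Definition 2.1.** Let $\mathcal U\subset \mathrm{Diff}^1(M)$ be open. The sets $\Lambda_g$ are *robustly transitive* on $\mathcal U$ if, for every $g\in\mathcal U$, the set $\Lambda_g$ lies in $U$ and contains a dense forward orbit.

**Definition 2.2.** A transitive set $\Lambda$ is an *attractor* of $g$ if $\Lambda=\bigcap_{n\ge0}g^n(W)$ for an open set $W$ with $g(\overline W)\subset W$. It is *thick* if $0<|\Lambda|<|M|$.

**Theorem 2.3.** *Let the sets $\Lambda_g$ be robustly transitive on $\mathcal U$. Then every $f$ from a residual subset of $\mathcal U$ has the following properties.*

a) *If $\Lambda_f$ is not an attractor, then the set $\{x\mid\omega(x)\subset\Lambda_f\}$ has zero volume.*

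b) *If $\Lambda_f$ is an attractor, then $\omega(x)=\Lambda_f$ for almost every $x$ in its basin.*

c) *Either $\Lambda_f=M$, or $|\Lambda_f|=0$.*

**Corollary 2.4.** *There is no trapping region whose maximal attractor is transitive and thick for all maps from a non-empty open subset of $\mathrm{Diff}^1(M)$.*

**Remark 2.5.** Genericity cannot be omitted. Bowen's horseshoe violates a) and c). The Anosov diffeomorphism of [BMOS], for which a horseshoe attracts almost every point, violates b). We make no claim about the $C^r$ topology with $r>1$.

Isolated chain recurrence classes of generic diffeomorphisms need not be robustly transitive [BCGP]. Our proof does not cover this case, and we leave it as a conjecture.

**Conjecture 2.6.** *Statements a)–c) hold for every isolated chain recurrence class of a $C^1$-generic diffeomorphism.*

For an open set $V$, let $W_g(V)=\bigcup_{n\ge0}g^{-n}(V)$. By $W^u(p)$ we mean the unstable manifold of the whole orbit of $p$. Theorem 2.3 follows from the next perturbation result.

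**Theorem 2.7.** *There is $c_*>0$, depending only on $M$, with the following property. Let the sets $\Lambda_g$ be robustly transitive on $\mathcal U$. Suppose that all periodic orbits of $f\in\mathcal U$ are hyperbolic, that $\Lambda_f$ is infinite, and that $p\in\Lambda_f$ is periodic. Let $V\supset M\setminus U$ be an open set that meets $W^u(p)$. Then for every measurable set $A$ there are maps $G$ arbitrarily $C^1$-close to $f$ such that*
$$|A\cap W_G(V)|\ge c_*|A|.$$

*Derivation of Theorem 2.3.* We use three properties of a generic $f$.

- Its periodic orbits are hyperbolic.
- Every compact transitive set is a Hausdorff limit of periodic orbits [Cr]. In particular, $\Lambda_f$ contains a periodic point $p$.
- The closure of $W^u(p)$ is Lyapunov stable [CMP].

The last property and transitivity give $\overline{W^u(p)}\supset\Lambda_f$. If $\Lambda_f$ is finite, then a) and b) are classical, so let it be infinite.

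Fix a countable base of $M$. Consider the countable family of sets $V$ of the form $M\setminus\overline{U_1}$ or $(M\setminus\overline{U_1})\cup O$. Here $U_1$ is a finite union of elements of the base, and $O$ is one such element. The function $g\mapsto|M\setminus W_g(V)|$ is upper semicontinuous, so we may assume that $f$ is a point of continuity for all these $V$.

Put $K_g=M\setminus W_g(V)$. As $g\to f$, the set $K_g$ enters any neighborhood of $K_f$, while $|K_g|\to|K_f|$. Hence $|K_f\setminus K_g|\to0$. Theorem 2.7 with $A=K_f$ now shows that $|K_f|=0$ whenever $V$ contains $M\setminus U$ and meets $W^u(p)$.

Choose $U_1$ with $\Lambda_f\subset U_1$ and $\overline{U_1}\subset U$. If $W^u(p)\subset\overline U$, then $\Lambda_f=\overline{W^u(p)}$ is isolated and Lyapunov stable, so it is an attractor. Thus in case a) the set $V=M\setminus\overline{U_1}$ meets $W^u(p)$. A point with $\omega(x)\subset\Lambda_f$ has an iterate in the null set $K_f$, and a) follows. Adding to $V$ any $O$ that meets $\Lambda_f$, we get b) in the same way.

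Finally, apply a) to $f$ and to $f^{-1}$. If $|\Lambda_f|>0$, then $\Lambda_f$ is an attractor for both maps. It is then open and closed, which proves c). $\square$

The rest of the paper is the proof of Theorem 2.7.

## 3. Construction of the balls

In this section we place many small balls in $M$ and modify $f$ inside them. The modified map will take straight segments from ball to ball, and we shall be free to choose the type of the next ball.

### 3.1. Constants

Assume that $|A|>0$. Choose open sets $V_0,V_1$ such that
$$M\setminus U\subset V_0,\qquad \overline{V_0}\subset V_1,\qquad \overline{V_1}\subset V,$$
the set $V_0$ meets $W^u(p)$, and $\overline{V_0}$ misses the orbit of $p$.

Let $\mathcal V\subset\mathcal U$ be the neighborhood of $f$ in which we look for $G$. Shrinking it, we assume that for all $g\in\mathcal V$ the unstable manifold of the continuation of $p$ meets $V_0$, and $\|Dg^{\pm1}\|\le L$ with $L\ge4$. Call a diffeomorphism *small* if it is $\varepsilon$-close to the identity in $C^1$. Choose $\varepsilon$ so that $f$ composed with at most five small diffeomorphisms lies in $\mathcal V$.

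By Bonatti, Díaz and Pujals [BDP], the set $\Lambda_f$ has a dominated splitting whose last bundle uniformly expands volume. This property extends to orbit segments near $\Lambda_f$. An orbit segment in $\overline U$ is near $\Lambda_f$ except for a bounded time at both ends. Hence there are $c_f,\lambda>0$ such that
$$\|Df^n(x)\|\ge c_fe^{\lambda n}\quad\text{if } x,\dots,f^nx\in\overline U.\tag{1}$$

The letters $c,C$ denote positive constants that depend only on $M$. The constants $c',C'$ may also depend on $f$ and $\varepsilon$. The main parameters are chosen in the following order.

1. A small $\theta$, a large integer $t_0$ and a small $\beta$, depending on $f$ and $\varepsilon$. The value of $\beta$ is specified in Subsection 5.2.
2. A large integer $m$.
3. A small radius $s$.

The symbol $o(1)$ refers to $s\to0$ with $m$ fixed.

A non-zero vector $u\in T_zM$ is called *$k$-suitable* if
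$$|Df^j u|\ge k\theta j^{-2}\,\|Df^j(z)\|\,|u|\qquad(1\le j\le m).$$
Let $J$ be uniformly distributed in the ball of radius $c\varepsilon$ around the identity of $T_zM$, and let $u$ be a unit vector. The component of $Ju$ along the most expanded direction of $Df^j(z)$ is less than $8\theta j^{-2}$ with probability at most $C\theta j^{-2}/\varepsilon$. We fix $\theta$ so that $Ju$ is $4$-suitable with probability at least $1/2$, for all $m$, $z$ and $u$.

### 3.2. Sources

To get a *random $r$-net*, take a maximal $r$-separated set. Replace each of its points, independently, by a uniform point of the ball of radius $2r$ around it. We call this ball a *cell*. Every ball of radius $r$ contains at most $C$ points of the net.

Our set $\mathcal Z$ of *centers* has three parts:

- the *source centers*, a realization of a random $m^2s$-net;
- the *relay centers*, a realization of a random $m^5s$-net;
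- the orbit of $p$.

A source or relay center $z$ is *clean* if no other center lies within $3s$ of it and
$$\operatorname{dist}(f^iz,\mathcal Z)\ge3L^{t_0}s\qquad(1\le i\le t_0).$$
From now on, *a ball* is the ball of radius $s$ around a clean center. The balls are disjoint and miss the orbit of $p$.

A ball is *terminal* if its center visits $V_1$ at one of the times $0,\dots,m$. All our perturbations of $f$ will have $C^0$-size $o(1)$. Hence terminal balls lie in $W_G(V)$ for all maps $G$ that we construct. At the center of a non-terminal ball, (1) holds for $n\le m$.

The first lemma says that a definite part of the volume comes to the source balls without touching any other ball.

**Lemma 3.1.** *For every $c_0\in(0,1)$ there is $c_2>0$, depending only on $c_0$ and $M$, with the following property. Let $\chi\colon M\to(0,1]$ be continuous, $m$ large and $s$ small. One can choose the source centers and an integer $n_0$ so that, for any relay centers, the source balls $B$ carry weights $\alpha_B>0$ satisfying the following. If $Z$ is a measurable subset of the union of the source balls and*
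$$\sum_B\alpha_B\frac{|Z\cap B|}{|B|}\ge2c_0\sum_B\alpha_B,\tag{2}$$
*then $\int_{E(Z)}\chi\ge c_2\int\chi$. Here $E(Z)$ is the set of $x$ such that, for some $0\le j<n_0$,*
$$f^jx\in Z,\qquad\operatorname{dist}(f^ix,\mathcal Z)>2s\quad(-m\le i<j).$$

*Proof.* Let $n_0=\lfloor c_1m^{2d}\rfloor$, where $c_1$ is a small constant. A *visit* of $x$ is a pair $(j,z)$ such that $0\le j<n_0$, $z$ is a source center, and $\operatorname{dist}(f^jx,z)<s$. The visit is *spoiled* in either of two cases:

- $f^ix$ is within $2s$ of a center for some $i\ne j$ in $[-m,n_0)$;
- $f^{j+i}x$ is within $4L^{t_0}s$ of a center for some $0\le i\le t_0$, the center $z$ at $i=0$ not being counted.

A point has at most one unspoiled visit, and the center of such a visit is clean. Let $N_1(x)$ and $N_2(x)$ be the numbers of all visits and of spoiled visits.

Almost every $x$ is non-periodic. For small $s$, the iterates of such a point under consideration lie in different cells. So the expectation of $N_1(x)$ is at least $c\,c_1$. The expected number of visits spoiled by source centers is at most $Cc_1^2+C'm^{-2d}$. For any choice of the relay centers, the other centers contribute at most $C'n_0^2m^{-5d}+o(1)$ to $\int N_2$.

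Take $c_1$ small and then $m$ large. Then some realization of the source centers satisfies
$$\int\chi\,(c_0N_1-2N_2)\ge c_2\int\chi .$$
Put $\alpha_B=\sum_{j<n_0}\int_{f^{-j}B}\chi$. Then $\sum\alpha_B\ge\int\chi(N_1-N_2)$. For $j<n_0$, the function $(\chi\circ f^{-j})\,|\det Df^{-j}|$ varies on each ball by a factor less than $2$. Thus (2) gives $\sum_j\int_{f^{-j}Z}\chi\ge c_0\sum\alpha_B$. It remains to subtract the spoiled visits. $\square$

We fix a continuous $\chi\colon M\to(0,1]$ with $\|\chi-1_A\|_{L^1}\le c_2|A|/10$. The constant $c_0$, depending only on $M$, will be specified in Subsection 5.3.

### 3.3. Relays

Every relay center $z$ gets a letter from the alphabet $\{0,1,*,e\}$ and a matrix $J_z$ that is $c\varepsilon$-close to the identity. Balls with the letter $e$ are called *exit balls*. For source centers we put $J_z=\mathrm{Id}$.

Let $K=m^{5d+4}$ and $n\le m$. A geodesic segment $I$ of length $Ks$ is *$n$-receding* if $f^{-i}|_I$ is $e^{-\lambda/4}$-Lipschitz for $1\le i<n$. For given $n$, a point $x$ is *$k$-free* if
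$$\operatorname{dist}(f^ix,\mathcal Z)>ks\quad(-n<i\le0),\qquad \operatorname{dist}(f^ix,\mathcal Z)>kL^{t_0}s\quad(1\le i\le t_0).$$

**Lemma 3.2.** *The relay centers, their letters and their matrices can be chosen so that the following holds. Let $I$ be $n$-receding, and let at least half of its length be $6$-free. Then for every letter there are a point $x\in I$ and a relay center $z$ with this letter such that:*

1) $\operatorname{dist}(x,z)\le s/100$;

2) *$x$ is $4$-free, except for its proximity to $z$ at time $0$;*

3) *$J_z$ takes the direction of $I$ to a $3$-suitable one.*

*In particular, $z$ is clean.*

*Proof.* Let $r=m^5s$. Choose the centers, letters and matrices independently at random.

For each $n$, take a finite family of $n$-receding segments that approximates every such segment pointwise up to $sL^{-m}/1000$. It can be chosen with at most $e^{C'm}$ members in any ball of radius $L^{2m}s$. It suffices to treat this family, with both $6$ and $4$ replaced by $5$, with $s/200$ in 1), and with $4$-suitability in 3).

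Fix a segment $I$ of the family and a letter. Cut $I$ into arcs of length $r$. Assign to each arc a cell that contains its $s$-neighborhood. We say that an arc $a$ *sees* an arc $a'$ if, for some $-n<i\le t_0$, the $6L^{t_0}s$-neighborhood of $f^i(a)$ meets the cell of $a'$. The case $a=a'$, $i=0$ is excluded. Each arc sees at most $C'm$ arcs.

At most $C'm$ arcs see themselves. Indeed, for $i<0$ the set $\{x\in I\mid\operatorname{dist}(x,f^ix)\le C'r\}$ has diameter $O(r)$, since $f^i$ contracts $I$. For $1\le i\le t_0$ this set lies within $O(r)$ of finitely many periodic points, since these points are hyperbolic.

Discard the arcs that see themselves. Split the others into at most $C'm$ classes, so that no arc sees an arc of its own class. If half of $I$ is $5$-free, then in some class the $5$-free points have total length at least $c'Ks/m$.

Fix a class and reveal all centers outside its cells. Let $\ell_a$ be the length of the part of $a$ that is $5$-free with respect to the revealed centers. With probability at least $c\,\ell_as^{d-1}r^{-d}$, the center in the cell of $a$ is within $s/200$ of this part and has the required letter and matrix. These events are independent. Any one of them gives the conclusion, because arcs of the class do not see each other or themselves. Hence the statement fails for $I$ with probability at most
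$$C'm\exp(-c'Km^{-5d-1})\le e^{-m^2}.$$
Each of these bad events is independent of all but $e^{C'm}$ of the others. The Lovász local lemma completes the proof. $\square$

### 3.4. Segments and their children

In each ball $B$ we use normal coordinates divided by $s$, so that $B$ is the unit ball of $\mathbb R^d$. Let $h_1$ be a small diffeomorphism supported in the balls and equal to $J_z$ on $\{|x|\le1/2\}$.

A *passage* of a map is an orbit segment of length $n\le m$ such that:

- it starts within $s/4$ of the center of a ball;
- it ends within $s/4$ of the center of a ball;
- in between, it stays at distance at least $3s/2$ from $\mathcal Z$.

Suppose that two points of a ball make $k$ successive passages each, and that the balls or the times differ. Then at some moment their orbits are more than $s$ apart. Hence
$$\text{the two points are at distance at least } sL^{-mk}.\tag{3}$$

Consider the starting points of the passages of $fh_1$ with given balls and given length $n$. Near this set, $f^nh_1$ is $o(1)$-close in $C^1$ to an affine map, in our coordinates. By (3), these sets are separated. So there is a diffeomorphism $h_2$, supported in the balls and $o(1)$-close to the identity in $C^1$, such that
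$$g_0=fh_1h_2$$
has the following property: $g_0^n$ is affine on each of these sets.

We consider segments $\sigma=\{x+tv\mid|t|\le1/10\}$ in non-terminal balls. Such a segment is

- *regular* if $|x|\le1/20$, $|v|=1$, and $J_zv$ is $2$-suitable;
- *admissible* if $|x|\le1/10$, $0.9\le|v|\le1.1$, and $J_zv$ is $1$-suitable.

**Lemma 3.3.** *Fix an admissible segment $\sigma$ and a letter. There are $\rho\le e^{-\lambda m/5}$ and a family of disjoint subsegments of $\sigma$, called its children, with relative lengths in $[\rho/2,\rho]$ and with the following properties.*

1) *All points of a child make a passage of $g_0$ to the same relay ball, which has the given letter. This passage is affine on the child. The image is a regular segment, unless the ball is terminal.*

2) *Let a child be chosen uniformly at random. Then each child has probability at most $CK\rho$. The chosen child meets a given subsegment of relative length $\delta\ge e^{-\lambda m/10}$ with probability at most $C\delta$.*

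*Proof.* Let $u=J_zv$. For $j\le m$, the curve $f^jh_1(\sigma)$ is $o(s)$-close to a straight segment of length $\ell_j=s|Df^ju|/5$. By (1), $\ell_j\ge c's\,e^{3\lambda j/4}$, with $c'$ independent of $t_0$. Let $n\in[0,m]$ maximize $e^{-\lambda j/2}\ell_j$. Then
$$\ell_n\ge c's\,e^{\lambda m/4},\qquad \ell_{n-i}\le e^{-\lambda i/2}\ell_n\quad(0\le i\le n).$$

The proportion of the $j$-th curve lying within $7s$ of $\mathcal Z$ is at most $C(m^{-2}+s/\ell_j)$. For $1\le j\le t_0$ it is zero, because $z$ is clean. We fix $t_0$ so large that the terms $Cs/\ell_j$, $j>t_0$, sum to less than $1/100$. For $1\le i\le t_0$, the proportion of the $i$-th image of the $n$-th curve lying within $7L^{t_0}s$ of $\mathcal Z$ is at most $C'(m^{-2}+s/\ell_n)$. So for large $m$, at least $9/10$ of the $n$-th curve is $7$-free.

Cut the $n$-th curve into portions of length $Ks$. Each portion is $o(s)$-close to an $n$-receding geodesic segment. At least three quarters of the portions satisfy the hypothesis of Lemma 3.2. Leaving out the two end portions, we obtain a relay ball for each of them. One ball can serve at most two portions, and we keep one of the two.

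In each chosen ball, take the piece of the curve of length $s/5$ centered at the point nearest to the center of the ball. Its preimages at the times $1,\dots,n-1$ stay at distance more than $3s$ from $\mathcal Z$. So, up to a shift by $o(s)$, it is the affine image of a subsegment of $\sigma$ as in 1).

The relative length of this subsegment is $(1+o(1))\,s/(5\ell_n)$. There are at least $c\,\ell_n/(Ks)$ such subsegments, with at most one for each portion. A portion has relative length $Ks/\ell_n\le e^{-\lambda m/10}$. This proves 2). $\square$

We fix a measurable choice of these families.

## 4. Concentration near finitely many points

In this section we prove the following statement. It is essential that the set $Y$ does not depend on $T$.

**Proposition 4.1.** *There are a map $g=g_0h_3$ and a finite subset $Y$ of the non-terminal exit balls with the following property. The diffeomorphism $h_3$ is supported in the balls and is as $C^1$-close to the identity as we wish. For infinitely many $T$ there is a measure $\nu_T$, carried by points within $s/4$ of the centers of the source balls, such that:*

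1) $\sum_B\alpha_B\,\nu_T(B)/|B|\ge\frac12\sum_B\alpha_B$.

2) *For $\delta\le s$, any set of diameter $2\delta$ has $\nu_T$-measure at most $C\delta^d(s/\delta)^\beta$.*

3) *The $g$-orbit of $\nu_T$-almost every $x$ comes to a terminal or exit ball, for the first time at a bounded moment $\tau(x)$. For $1\le j\le\tau(x)$, the point $g^jx$ is either within $s/3$ of the center of a relay ball, or at distance at least $1.4s$ from $\mathcal Z$. The first case occurs at least once in any $m$ consecutive moments.*

4) *If the ball reached is not terminal, then $\tau(x)\ge T$. The distance from such end points $g^{\tau(x)}x$ to $Y$ tends to zero uniformly as $T\to\infty$. Every point of $Y$ is a limit of such end points.*

### 4.1. Words and kicks

For $t\ge1$, let $w_t$ be the binary expansion of $t$ followed by the letter $*$. Its length is $k_t\le\log_2t+2$. None of the words $w_t$, $*$, $e$ is a prefix of another.

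Let $P_t$ be the set of points of the non-terminal $*$-balls that make $k_t$ successive passages of $g_0$ to relay balls spelling $w_t$. We require all these balls, except possibly the last one, to be non-terminal. Put $\rho_t=sL^{-mk_t}/10$. By (3), the $\rho_t$-neighborhoods of the sets $P_t$ are disjoint.

Let $\xi_t$ be independent random affine maps of $\mathbb R^d$, called *kicks*. The coefficients of $\xi_t-\mathrm{id}$ are independent and uniform in $[-a_t,a_t]$, where
$$a_t=a_0L^{-mk_t}/t .$$
Let $h_3$ equal $\xi_t$ on the $\rho_t/2$-neighborhood of $P_t$. Let it be the identity outside the $\rho_t$-neighborhoods. With standard cut-off functions, the $t$-th perturbation has $C^1$-size at most $Ca_0/t$. So $h_3$ is a $C^1$ diffeomorphism. We take $a_0$ so small that kicks move points by less than $\rho_t/2$ and take regular segments to admissible ones.

For given kicks and given $T=2^{j_1+1}$, we define a Markov chain on segments. To *write a letter* means to choose a random child for this letter and pass to its image. The chain stops as soon as it is in a terminal ball. We then say that it is *absorbed*, and all its later states are equal to a symbol $\dagger$.

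- Choose a source ball $B$ with probability proportional to $\alpha_B$. In each source ball a $2$-suitable unit vector $v_B$ is fixed. Start with the segment with direction $v_B$ whose midpoint is uniform in the disc $\{x\perp v_B,\ |x|\le1/20\}$.
- Write $*$. Call the result $S_1$.
- For $1\le t<T$, toss a fair coin. On tails, write $*$ starting from $S_t$. On heads, write $w_t$ starting from $\xi_t(S_t)$. Call the result $S_{t+1}$.
- Starting from $S_T$, write $e$.

Pulling the children back by the affine maps, we get nested subsegments of the initial segment.

Their points follow true orbits of $g$. Indeed, suppose that the coin shows heads and the word $w_t$ is completed. Then $\xi_t(x)\in P_t$ for the selected points $x$, so $h_3(x)=\xi_t(x)$. In all other cases the selected points lie outside the support of $h_3$, by (3). This causes a discrepancy only when the coin shows heads and the chain is absorbed in the middle of $w_t$. Then the true orbit stays within $s/20$ of the orbit of $\xi_t(x)$ until absorption. So statement 3) of Proposition 4.1 holds for all selected points.

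Cut the exit balls into pieces of diameter at most $s/T$. The *label* $\mathsf b$ of a path is the piece containing the midpoint of its last segment, or $\dagger$ if the path is absorbed.

### 4.2. The chain forgets the details of its state

For $2^j\le t<2^{j+1}$, round the regular segment $S_t$ to a regular segment $\hat S_t$ of the same ball, taken from a finite net, with an error at most $a_t/t$. The numbers $a_t$ decay polynomially. So there is a constant $A_0$, independent of $j$ and $T$, such that the $j$-th net together with $\dagger$ has at most $N_j=2^{A_0j}$ elements. We may also assume that there are at most $N_{j_1+1}$ labels.

Let $\mathcal F_t$ be generated by the path up to $S_t$. Denote by $\mathbb P$ the law of the chain for given kicks, and by $\|\cdot\|$ the $\ell^1$-norm.

**Lemma 4.2.** *There are moments $t_j\in[2^j,2^{j+1})$, $1\le j\le j_1$, and Markov kernels $R_j$ from the $j$-th net to the labels, depending on the kicks, such that*
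$$\mathbb E\,\big\|\mathbb P(\mathsf b\in\cdot\mid\mathcal F_{t_j})-R_j(\hat S_{t_j},\cdot)\big\|\le C\sqrt{A_0}\sum_{i\ge j}\sqrt{i\,2^{-i}} .$$
*The expectation is taken over both the path and the kicks.*

*Proof.* We use downward induction on $j$. Let $X=\mathsf b$ if $j=j_1$, and $X=\hat S_{t_{j+1}}$ otherwise. The entropy of $X$ is at most $\log N_{j+1}$.

Consider the information about $X$ given by the $t$-th coin, conditionally on the kicks and on $\mathcal F_t$. By the chain rule, these quantities sum to at most the entropy of $X$. So one of them, with $t\in[2^j,2^{j+1})$, is at most $2^{-j}\log N_{j+1}$. Take this $t$ for $t_j$.

Let $\mu^0$ and $\mu^1$ be the conditional laws of $X$ given the kicks, $\mathcal F_t$, and tails or heads respectively. By Pinsker's inequality,
$$\mathbb E\|\mu^1-\mu^0\|\le C\sqrt{A_0\,j\,2^{-j}} .$$

The kick $\xi_t$ is used only at the moment $t$, and only on heads. Hence $\mu^0$ does not depend on $\xi_t$. Also $\mu^1=\Psi(\xi_tS_t)$, where the function $\Psi$ depends only on the later kicks. The segment $S_t$ is independent of $\xi_t$ and of the later kicks.

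Let $\overline\Psi(S)$ be the average of $\Psi(\xi_tS)$ over $\xi_t$. By convexity,
$$\mathbb E\|\overline\Psi(S_t)-\mu^0\|\le\mathbb E\|\mu^1-\mu^0\| .$$
Thus the conditional law $(\mu^0+\mu^1)/2$ of $X$ is, on average, within $2\,\mathbb E\|\mu^1-\mu^0\|$ of $\overline\Psi(S_t)$.

An affine map $\zeta$ that is $Ca_t/t$-close to the identity takes $\hat S_t$ to $S_t$. The laws of $\xi_t\zeta$ and $\xi_t$ differ by at most $C/t$ in total variation. So $\|\overline\Psi(S_t)-\overline\Psi(\hat S_t)\|\le C/t$.

Put $R_j=\overline\Psi$ if $j=j_1$. Otherwise let $R_j$ be $\overline\Psi$ followed by $R_{j+1}$. Markov kernels do not increase $\ell^1$-distances, so the errors add up. $\square$

The bounds of Lemma 4.2 are summable in $j$. For given kicks, let $e_j$ be the error in Lemma 4.2 averaged over the path only. Choose $j_0$ so that, for every $T$, the inequality
$$\sum_{j_0\le j\le j_1}e_j\le1/100\tag{4}$$
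holds with probability at least $1/2$. Then some sequence of kicks satisfies (4) for infinitely many $T$. We fix these kicks, and hence the map $g$. Only these values of $T$ are used below.

### 4.3. The targets

**Lemma 4.3.** *There is $N$ such that for every large $T$ there is a measure $\mathbb Q_T$ on paths with the following properties. Its mass is at least $1/2$, and it is carried by paths with at most $N$ different labels. On the $\sigma$-algebra generated by the initial segment and the first $k$ passages, its density with respect to $\mathbb P$ is at most $2$ for $k=1$, and at most $2e^k$ for every $k$.*

*Proof.* For $j=j_1+1$, let $\mathcal F_{t_j}$ stand for the full $\sigma$-algebra, and let $R_j$ be the identity kernel on the labels. Choose a probability measure $\pi$ on the labels that dominates all the measures $2^{-j}N_j^{-1}R_j(S,\cdot)$. This is possible because their masses sum to at most one. Put $D_j=2^{j+1}N_j$ and $p_j(\cdot)=\mathbb P(\mathsf b=\cdot\mid\mathcal F_{t_j})$. Consider the event
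$$\Gamma=\{p_j(\mathsf b)\le D_j\pi(\mathsf b)\ \text{ for all } j_0\le j\le j_1+1\}.$$
If the $j$-th inequality fails, then $p_j(\mathsf b)>2R_j(\hat S_{t_j},\mathsf b)$. This has probability at most $2e_j$. By (4), $\mathbb P(\Gamma)\ge0.98$.

For a label $l$ with $\pi(l)>0$, let $\mathbb P_l$ be the restriction of $\mathbb P$ to $\Gamma\cap\{\mathsf b=l\}$, divided by $\pi(l)$. Its density on $\mathcal F_{t_j}$ is at most $D_j$. The $\pi$-average of the measures $\mathbb P_l$ is $\mathbb P|_\Gamma$.

Fix $j_*\ge j_0$ such that $D_j\le\exp(2^{j-1})$ for $j>j_*$, and let $N=\lceil10^4D_{j_*}\rceil$. Sample $N$ labels independently from $\pi$, and average the corresponding measures $\mathbb P_l$. Let $q$ be the density of the result on $\mathcal F_{t_{j_*}}$. At each point, $q$ has mean $\mathbb P(\Gamma\mid\mathcal F_{t_{j_*}})\le1$ and variance at most $D_{j_*}/N$. So for some sample, $q$ is within $1/100$ of its mean in $L^1(\mathbb P)$.

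Restrict this average to $\{q\le2\}$, and call the result $\mathbb Q_T$. Its mass is at least $0.95$. The first $k$ passages are $\mathcal F_{t_j}$-measurable if $k\le2^j$. This gives the density bounds. $\square$

*Proof of Proposition 4.1.* If a path is not absorbed, replace its last subsegment by the concentric one that is $T$ times shorter. Choose a uniform point in the last subsegment of the path. Let $\nu_T$ be the distribution of this point under $\mathbb Q_T$, multiplied on each source ball $B$ by $|B|\sum_{B'}\alpha_{B'}/\alpha_B$. Then 1) and 3) hold.

For each label other than $\dagger$ that has positive $\mathbb Q_T$-measure, pick an end point of a path with this label. Pass to a subsequence of $T$ along which these at most $N$ points converge. Their limits form the set $Y$ of *targets*, and 4) holds.

To prove 2), fix the initial segment and a subsegment $I$ of relative length $\delta$. It suffices to bound the conditional mass of $I$ by $C\delta^{1-\beta}$, since the initial segments are uniformly distributed in the transversal direction. For $\delta\ge e^{-\lambda m/10}$, the bound $C\delta$ follows from Lemma 3.3 and the case $k=1$ of Lemma 4.3.

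Let $\delta$ be smaller, and put
$$k=\Big\lceil\frac{5\log(1/\delta)}{\lambda m}\Big\rceil\le\frac{15\log(1/\delta)}{\lambda m}.$$
Stop a path at its first subsegment of relative length at most $\delta$, or at its last subsegment if there is no such one. This takes at most $k$ passages. For fixed coins, the stopped subsegments are disjoint, and each has $\mathbb P$-probability at most $(CK)^k$ times its relative length.

A short stopped subsegment that meets $I$ lies in $3I$. On a long one the final point is uniform, except for the shortening by the factor $T$. If this shortening occurs, then $T\le k$. Together with Lemma 4.3, this bounds the mass of $I$ by $C\delta\,(e^2CK)^k$. Since $\log K=O(\log m)$, this is at most $C\delta^{1-\beta}$ for large $m$. $\square$

## 5. Thickening

In this section we perturb $g$ along the orbits selected above, so that a definite volume follows them.

### 5.1. One step

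Fix a finite atlas of volume preserving charts on $M$. All cubes in this section are taken in these charts.

**Lemma 5.1.** *There is $\gamma=\gamma(\varepsilon)\in(0,1)$ such that for every sufficiently small cube $Q$ and every measurable $X\subset Q$ there is a small diffeomorphism $\varphi$, compactly supported in the interior of $Q$, with*
$$|\varphi^{-1}X|\ge|X|+\gamma\min(|X|,|Q\setminus X|).$$

*Proof.* We look for a smooth compactly supported field $u$ with $\|Du\|_\infty\le1$ and
$$\int_X\operatorname{div}u\ge c\min(|X|,|Q\setminus X|).$$
Then $\varphi^{-1}=\mathrm{id}+tu$ works, where $t$ is a small multiple of $\varepsilon$. To see this, compute the change of volume on the smaller of the two sets. Since $\int_Q\operatorname{div}u=0$, we may assume that $X$ has density $\alpha\le1/2$ in $Q$.

First let $\alpha\ge2^{-d-1}$, and rescale $Q$ to the unit cube. By Bogovskii's theorem [Bog], there is $v\in W^{1,2}_0(Q)$ with
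$$\operatorname{div}v=1_X-\alpha,\qquad\|Dv\|_2\le C.$$
By Lipschitz truncation [AF, DMS], for every $\mu>0$ there is $u\in W_0^{1,\infty}(Q)$ with $\|Du\|_\infty\le C\mu$ and $|\{u\ne v\}|\le C\mu^{-2}$. Then $\|Du-Dv\|_1\le C/\mu$, so
$$\int_X\operatorname{div}u\ge\alpha(1-\alpha)-C/\mu .$$
Take for $\mu$ a large constant. Then shrink the support slightly, mollify and normalize.

If $\alpha<2^{-d-1}$, consider the maximal dyadic subcubes in which the density of $X$ exceeds $2^{-d-1}$. They cover almost all of $X$, and the density in them is at most $1/2$. Apply the first case in finitely many of them that cover half of $X$. $\square$

### 5.2. The tree of cubes

Put
$$C_1=3+3d\log L,\qquad b=\frac{\gamma^2}{6C_1},\qquad\eta=\frac b{10},\qquad\delta_j=\kappa^{j+1}s .$$
Here $\kappa\le1/(2L)$ is small in terms of $\eta$ and $L$. In particular, we may assume that $\log|\det Dg|$ varies by at most $\eta$ on cubes of side $\delta_0$. Indeed, $h_1$ has bounded second derivatives in the rescaled coordinates, while $h_2$ and $h_3$ are as $C^1$-close to the identity as we wish.

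For each $T$ we build a finite tree of disjoint closed cubes. Each cube carries a measure. We use the following way of *cutting* a measure at level $j$.

Shrink every cube of a grid with mesh $\delta_j$ by the factor $1-c\eta$. Call the concentric cube shrunk by the factor $1-2c\eta$ its *core*. Among a fixed finite list of shifts of the grid, there is one for which the cores carry at least $1-\eta$ of the measure. Keep the shrunk cubes whose cores have positive measure. Restrict the measure to the cores, and multiply it by a constant so as to restore the total mass.

The cubes of level $0$ are obtained by cutting $\nu_T$ in each source ball. A cube is a *leaf* if it lies in a terminal or exit ball. If a cube $Q$ of level $j$ is not a leaf, push its measure forward by $g$ and cut it at level $j+1$. The resulting cubes are the *successors* of $Q$. For small $\kappa$ they lie in the interior of $g(Q)$.

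Proposition 4.1 gives the following properties.

**(T1)** Cubes of level $0$ lie in source balls. Cubes of higher levels are at distance more than $s$ from the source centers. Taking preimages, we see that cubes of different levels are disjoint, even if they belong to different trees.

**(T2)** Take a point of a cube that is not a leaf. Its backward orbit, including the point itself, meets a ball in fewer than $m$ steps. The first ball that it meets is neither terminal nor an exit ball.

**(T3)** Non-terminal leaves have level at least $T$, and they tend to $Y$ as $T\to\infty$.

Let $w(Q)$ be the mass of $Q$. Put $\omega(Q)=1$ at level $0$, and $\omega(Q')=\omega(Q)/\max_Q|\det Dg|$ for the successors $Q'$ of $Q$. At level $j$ we have
$$\omega(Q)|Q|\le|g^{-j}Q|\le e^{\eta j}\omega(Q)|Q|.\tag{5}$$

Let $r_j=c\eta\delta_jL^{-j}$. The preimage under $g^j$ of the core of $Q$ is covered by balls of radius $r_j$ whose halves are disjoint and lie in $g^{-j}Q$. So statement 2) of Proposition 4.1 gives
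$$w(Q)\le C(1-\eta)^{-j-1}(s/r_j)^\beta|g^{-j}Q| .$$
We choose $\beta$ so that $(s/r_j)^\beta\le2e^{\eta j}$ for all $j$. This choice depends only on $f$ and $\varepsilon$. Then
$$w(Q)\le C_0e^{bj}\omega(Q)|Q|,\tag{6}$$
where $C_0\ge1$ depends only on $M$.

A subset $X$ of the cubes of level $j$ has *deficit* $D$ if
$$\omega(Q)\,|X\cap Q|\ge w(Q)/D$$
for each of these cubes. By (6), the bound for $D=\Delta_j:=2C_0e^{bj}$ holds in every cube in which $X$ has density at least $1/2$.

Given a set at level $j+1$, its *pullback* is its preimage under $g$ together with all leaves of level $j$. To *thicken* a set at level $j$ means to replace it by its preimage under the maps of Lemma 5.1, one map in each cube that is not a leaf. The definitions give the following rule.

**(R)** Suppose that a set at level $j+1$ has deficit $D$. Then its pullback has deficit $\max(D,\Delta_j)$, and the thickened pullback has deficit $\max\big(D/(1+\gamma),\Delta_j\big)$.

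### 5.3. Three stages

Let $H$ be a large integer and $H'=2H+\lceil C_1H/\gamma\rceil$. By the choice of $b$,
$$bH'\le\gamma H/2 .\tag{7}$$
We pass to subsequences of $T$ without further notice. In particular, we assume that $T>H'$, that the trees coincide up to level $H'$, and that the masses of these common cubes converge. We use the limit masses for them.

*Levels from $H'$ on.* Start from the last level, and pull back and thicken at every level down to $H'$. Since $e^b\le1+\gamma$, rule (R) gives a set $X^T_{H'}$ of deficit $\Delta_{H'}$, up to an error that vanishes as $T\to\infty$. Let $u$ be the weak limit of the indicators of these sets. Put
$$Z_{H'}=\{u\ge e^{-H}\}.$$
For $H\le j<H'$, let $Z_j$ be the pullback of $Z_{j+1}$.

*Levels from $2H$ to $H'-1$.* At each of these levels, pull back $X^T_{j+1}$. Then apply Lemma 5.1 in all cubes of a fine subdivision of the non-leaf cubes. Call the result $X_j^T$.

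Let the mesh of the subdivision tend to zero slowly enough as $T\to\infty$. Then the weak limit $v$ of the indicators is replaced by a function that is at least $v+\gamma\min(v,1-v)$. This map is increasing in $v$, and $C_1H/\gamma$ of its iterates take $e^{-H}$ above $1-L^{-3dH}$. Hence
$$\limsup_{T\to\infty}|Z_{2H}\setminus X^T_{2H}|\le L^{-3dH}|M|.\tag{8}$$

*Levels below $2H$.* We make no perturbation at the levels $H,\dots,2H-1$. They are reserved for Section 6. At the levels $H-1,\dots,0$ we pull back and thicken, starting from $Z_H$. This gives a set $Z_0$. These perturbations do not depend on $T$.

Let us estimate $Z_0$. For a cube of level $H'$ we have $|Z_{H'}\cap Q|\ge\int_Qu-e^{-H}|Q|$. Decrease the mass of each such cube by $e^{-H}\Delta_{H'}\omega(Q)|Q|$, but not below zero, and decrease the masses of its ancestors accordingly. For the new masses, $Z_{H'}$ has deficit $\Delta_{H'}$. By (5) and (7), the total loss of mass is at most $2C_0e^{-H/2}|M|$.

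By (R) and (7), the set $Z_0$ has deficit $2C_0$ for the new masses. Together with statement 1) of Proposition 4.1, this shows that for large $H$
$$Z_0\ \text{ satisfies (2) with }\ c_0=\frac1{10C_0}.\tag{9}$$

Let $\varphi_T$ be the product of all thickening maps for the $T$-th tree. Their supports are disjoint by (T1), so $\varphi_T$ is small. By the Arzelà–Ascoli theorem, we may assume that the maps $\varphi_T$ and their inverses converge uniformly. The maps $g\varphi_T$ have the following properties.

**(G1)** The orbit of a point of $Z_0$ runs through the cubes until it comes to a terminal leaf or to $Z_{2H}$. This part of the orbit does not depend on $T$.

**(G2)** The orbit of a point of $X^T_{2H}$ runs through the cubes of the $T$-th tree until it comes to a leaf.

## 6. Connecting the targets

It remains to send the points of $Y$ to $V$. A connecting orbit may pass through the tree, where the map depends on $T$. We correct it at the reserved levels, and in this way obtain one perturbation that works for all large $T$.

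### 6.1. Perturbation boxes

A *tiled cube* in a chart is the image, under a homothety and a translation, of a certain standard open cube. The standard cube has a locally finite tiling by closed cubes with faces parallel to the coordinate hyperplanes. Its center is interior to a tile.

**Theorem 6.1** ([BC, Théorème 2.1]). *For every diffeomorphism $h$ and every $\varepsilon>0$ there are an integer $N_h$ and a finite atlas with the following property. Let $\mathcal C$ be a tiled cube in one of these charts, disjoint from its first $N_h$ iterates. Let $(x_i,y_i)$, $1\le i\le l$, be pairs of points of $\mathcal C$, each pair lying in one tile. Then there are a small diffeomorphism $\psi$, equal to the identity outside $\bigcup_{t<N_h}h^t(\mathcal C)$, and indices $1=i_0<\dots<i_{k+1}=l+1$ such that*
$$(h\psi)^{N_h}x_{i_j}=h^{N_h}y_{i_{j+1}-1}\qquad(0\le j\le k).$$

We call $\mathcal C$ a *box* for $h$, and the above union its *support*. The map $\psi$ preserves every $h^t(\mathcal C)$, so it is $C^0$-close to the identity if the box is tiny.

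We use the theorem as follows. Take finitely many boxes with disjoint supports, and a map $G$ that agrees on each support with the map for which the box was made. Consider a finite pseudo-orbit of $G$ whose ends are outside the supports and whose only jumps are inside tiles. Apply the theorem to the boxes one at a time, listing all visits to the box. We obtain a small $\psi$ and a true orbit of $G\psi$ that has the same ends and is not longer.

We assume from the start that $t_0\ge N_f+2$. We also take $H\ge N(d+1)(N_g+1)$.

Let $\Omega$ be the union of the cubes of level $2H$. For $1\le i\le N$ and $0\le k\le d$, put
$$l(i,k)=\big((N-i)(d+1)+k+1\big)(N_g+1).$$

**Lemma 6.2.** *Fix $i$. For each $k$ there are finitely many disjoint boxes for $g$, arbitrarily tiny, whose supports lie in non-leaf cubes of the $N_g$ consecutive levels starting with $2H-l(i,k)$. They can be chosen so that the following holds for some $\rho_0>0$. If $z,z'\in\Omega$ are $\rho_0$-close, then for some $k$ the points $g^{-l(i,k)}z$ and $g^{-l(i,k)}z'$ lie in one tile of the $k$-th family.*

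*Proof.* We cover $\Omega$ by the images of the interiors of tiles, one family after another. Suppose that the compact set left uncovered by the first $k$ families has Hausdorff dimension at most $d-k$. Let $F$ be its preimage under $g^{l(i,k)}$. The set $F$ and its first $N_g$ iterates lie in the interiors of non-leaf cubes of the required levels.

In each chart of Theorem 6.1, take a translated dyadic grid. Cover $F$ by the interiors of finitely many sets $F_q$, where $F_q$ is a finite union of tiny dyadic cubes of the $q$-th chart. Fill $\operatorname{int}F_q\setminus\bigcup_{q'<q}F_{q'}$ with countably many disjoint open dyadic cubes, up to their faces. These cubes are our boxes.

The points of $F$ that are not interior to a tile lie in countably many coordinate hyperplanes. By the slicing inequality for Hausdorff measures, for almost all translations of the grids these points form a set of dimension at most $d-k-1$. For $k=d$ this set is empty.

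Thus $d+1$ families cover $\Omega$. Take a finite subcover, and let $\rho_0$ be its Lebesgue number. $\square$

### 6.2. The connections

**Proposition 6.3.** *There is a small diffeomorphism $\psi$, arbitrarily $C^0$-close to the identity and independent of $T$, with the following properties. Its support misses all cubes of levels at least $2H$. For all large $T$, a fixed neighborhood of $Y$ lies in $W_{G_T}(V)$, where $G_T=g\varphi_T\psi$.*

*Proof.* We treat the targets $y_1,y_2,\dots$ one at a time. Let $G_T$ denote the maps with the perturbations already made, and let $G_\infty$ be their uniform limit. Suppose that the $G_\infty$-orbits of $y_1,\dots,y_{i-1}$ enter $V_0$. This persists if the new boxes are tiny enough. Let $y=y_i$.

*Step 1. The boxes.* We use the boxes of Lemma 6.2 for this $i$, and two boxes for $f$.

The first box for $f$ is centered at $g(y)$. Exit balls are clean, so $G_T=f$ along the first $N_f$ iterates of this point. These iterates are distinct. By (T2), they miss all cubes. They also miss the corresponding iterates of the other targets, and we take all such boxes tiny enough to have disjoint supports.

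The second box for $f$ will be placed in a small neighborhood of the orbit of $p$. We take this neighborhood so small that it meets no earlier support, and that its first $m+N_f$ forward and backward iterates meet no ball. All the maps $G_T$ equal $f$ there.

The supports of all these boxes are disjoint. They miss $V_0$, since they lie near the orbit of $p$ or near the first $m$ iterates of centers of non-terminal balls.

*Step 2. Comparison of the maps $G_T$.* Let $\Omega_n$ be the union, over all trees, of the cubes of level $2H+n$. Thus $\Omega_0=\Omega$. The sets $\Omega_n$ are disjoint, and the maps $G_T$ coincide outside their union. Every $\varphi_T$ preserves each $\Omega_n$, and $G_T^{-1}(\Omega_{n+1})\subset\Omega_n$. So an orbit can enter the union only through $\Omega$.

Suppose that the $G_{T_0}$-orbit of $z\in\Omega$ runs through $\Omega_0,\dots,\Omega_{n-1}$ and comes to a point $x$. Then $z'=G_T^{-n}x$ also lies in $\Omega$. We claim that $z'$ is close to $z$, uniformly in $z$ and $n$, if $T$ and $T_0$ are large.

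Indeed, at level $j$ the maps $\varphi_T$ move points by at most $C\delta_j$, and $\kappa L\le1/2$. So for $k\le n$, both $G_T^{k-n}x$ and $G_{T_0}^{k-n}x$ are within $C\delta_{2H+k}$ of $g^{k-n}x$. Consequently,
$$\operatorname{dist}(z,z')\le CL^k\delta_{2H+k}+\max_{k'\le k}\ \sup_M\ \operatorname{dist}(G_T^{-k'},G_{T_0}^{-k'}).$$
This bound also holds for $k>n$. The first term is small for large $k$. For fixed $k$, the second term is small for large $T$ and $T_0$. We fix $T_0$ so that $\operatorname{dist}(z,z')\le\rho_0$ for all $T\ge T_0$.

*Step 3. A pseudo-orbit for $G=G_{T_0}$.* By statements 3) and 4) of Proposition 4.1, the backward $g$-orbit of $y$ stays in $U$. It meets no source ball, it meets no exit ball after leaving $y$, and it visits a ball at least once in every $m$ steps. So it misses the supports of all later perturbations, and it is also the backward $G$-orbit of $y$.

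If the forward $G$-orbit of $y$ enters $V_0$, we take this orbit. Otherwise $y\in\Lambda_G$. The set $\Lambda_G$ contains $p$, and it is transitive because $G\in\mathcal U$. This is the only place, apart from (1), where robust transitivity is used.

Hence orbits that start arbitrarily close to $G(y)$ come arbitrarily close to $p$. They accumulate on a point $q$ of the local stable manifold that is not on the orbit of $p$. We may take $q$ as close to this orbit as we wish. By the inclination lemma, some points arbitrarily close to $q$ have orbits that enter $V_0$.

Center the second box for $f$ at $q$. We obtain a pseudo-orbit of $G$ from $y$ to a point $x_*\in V_0$. It has one jump in the central tile of each of the two boxes for $f$.

*Step 4. A pseudo-orbit for $G_T$.* Let $T\ge T_0$. Consider each maximal piece of our pseudo-orbit inside $\bigcup\Omega_n$. Replace it by the piece of the $G_T$-orbit that leads to the same next point, or to $x_*$ if the piece is the last one. By Step 2, this creates a jump from $z$ to $z'$ in $\Omega$ of size at most $\rho_0$.

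Move this jump $l(i,k)$ steps back, with $k$ given by Lemma 6.2. This is legitimate. The numbers $l(i,k)$ decrease with $i$, so the boxes of the earlier targets lie at lower levels, and $G_T=g$ at the levels in between.

We get a pseudo-orbit of $G_T$ from $y$ to $x_*$ with all its jumps inside tiles. Its length $n_*$ does not depend on $T$.

Choose $T_1\ge T_0$ so that $G_{T_1}$ is very close to $G_\infty$, in terms of $n_*$, $L$ and $\operatorname{dist}(x_*,M\setminus V_0)$. Theorem 6.1 gives a small $\psi_i$ such that $G_{T_1}\psi_i$ takes $y$ to $x_*$ in at most $n_*$ steps. By the choice of $T_1$, the orbit of $y$ under $G_\infty\psi_i$ enters $V_0$. This completes the induction.

The supports of the maps $\psi_i$ are disjoint, so their product $\psi$ is small. Entering $V_0$ is an open condition on the point and on the map in the $C^0$ topology. The Proposition follows. $\square$

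## 7. The escaping volume

Now we can complete the proof of Theorem 2.7. The map
$$G_T=fh_1h_2h_3\varphi_T\psi$$
lies in $\mathcal V$. By (T3) and Proposition 6.3, for large $T$ all leaves lie in $W_{G_T}(V)$. The support of $\psi$ misses the cubes of levels at least $2H$. So (G2) gives
$$X^T_{2H}\subset W_{G_T}(V).$$

Let $E=E(Z_0)$ be the set of Lemma 3.1. By (9), $\int_E\chi\ge c_2\int\chi$. By (T2), the supports of $h_1,h_2,h_3$ and $\varphi_T$ lie in the first $m$ forward images of the balls, the balls themselves included. So the $f$-orbit of a point of $E$ avoids these supports until it comes to $Z_0$. Then (G1) applies. Thus, in at most $n_0+2H$ steps, the map $g\varphi_T$ takes every point of $E$ to a terminal ball or to $Z_{2H}$.

Until then, these orbits stay at a positive distance from the non-leaf cubes of levels at least $2H$, uniformly in $T$. Hence the corresponding pieces of $G_T$-orbits do not depend on $T$ either. They converge to the unperturbed pieces as $\psi$ tends to the identity in $C^0$.

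The set $Z_{2H}$ is fixed before $\psi$, and the Jacobians are uniformly bounded. So for a suitable $\psi$, all points of $E$, except for a set of arbitrarily small volume, still come to a terminal ball or to $Z_{2H}$ under $G_T$.

By (8), the points that come to $Z_{2H}\setminus X^T_{2H}$ in this way have, for large $T$, total volume at most
$$2n_0L^{d(n_0+2H)}L^{-3dH}|M| .$$
This tends to zero as $H\to\infty$.

We choose first $H$, then $\psi$, and then $T$, and put $G=G_T$. We obtain
$$\int_{W_G(V)}\chi\ge\frac{c_2}2\int\chi .$$
By the choice of $\chi$, this gives $|A\cap W_G(V)|\ge c_2|A|/4$. The constant $c_*=c_2/4$ depends only on $M$. Theorem 2.7 is proved, and with it Theorem 2.3. $\square$

## References

[ABD] F. Abdenur, C. Bonatti, L. J. Díaz, Non-wandering sets with non-empty interiors, *Nonlinearity* 17 (2004).

[AF] E. Acerbi, N. Fusco, An approximation lemma for $W^{1,p}$ functions, in *Material Instabilities in Continuum Mechanics*, Oxford Univ. Press, 1988.

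[AP] J. F. Alves, V. Pinheiro, Topological structure of (partially) hyperbolic sets with positive volume, *Trans. Amer. Math. Soc.* 360 (2008).

[AB] A. Avila, J. Bochi, A generic $C^1$ map has no absolutely continuous invariant probability measure, *Nonlinearity* 19 (2006).

[Bog] M. E. Bogovskii, Solution of the first boundary value problem for the equation of continuity of an incompressible medium, *Soviet Math. Dokl.* 20 (1979).

[BC] C. Bonatti, S. Crovisier, Récurrence et généricité, *Invent. Math.* 158 (2004).

[BCGP] C. Bonatti, S. Crovisier, N. Gourmelon, R. Potrie, Tame dynamics and robust transitivity: chain-recurrence classes versus homoclinic classes, *Trans. Amer. Math. Soc.* 366 (2014).

[BDP] C. Bonatti, L. J. Díaz, E. R. Pujals, A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources, *Ann. of Math.* 158 (2003).

[BMOS] C. Bonatti, S. Minkov, A. Okunev, I. Shilin, Anosov diffeomorphism with a horseshoe that attracts almost any point, arXiv:1802.03977.

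[Bo] R. Bowen, A horseshoe with positive measure, *Invent. Math.* 29 (1975).

[BR] R. Bowen, D. Ruelle, The ergodic theory of Axiom A flows, *Invent. Math.* 29 (1975).

[CMP] C. Carballo, C. Morales, M. J. Pacifico, Homoclinic classes for generic $C^1$ vector fields, *Ergodic Theory Dynam. Systems* 23 (2003).

[Cr] S. Crovisier, Periodic orbits and chain-transitive sets of $C^1$-diffeomorphisms, *Publ. Math. IHÉS* 104 (2006).

[DM] L. De Masi, A. Marchese, Lipschitz solvability of prescribed Jacobian and divergence for singular measures, arXiv:2603.28912.

[DMS] L. Diening, J. Málek, M. Steinhauer, On Lipschitz truncations of Sobolev functions (with variable exponent) and their selected applications, *ESAIM Control Optim. Calc. Var.* 14 (2008).

[FK] J. Fischer, O. Kneuss, Bi-Sobolev solutions to the prescribed Jacobian inequality in the plane with $L^p$ bounds and applications to nonlinear elasticity, *J. Differential Equations* 266 (2019).

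[I] Yu. Ilyashenko, Thick attractors of boundary preserving diffeomorphisms, *Indag. Math.* 22 (2011).

[IN] Yu. Ilyashenko, A. Negut, Invisible parts of attractors, *Nonlinearity* 23 (2010).

[IV] Yu. Ilyashenko, D. Volk, Cascades of $\varepsilon$-invisibility, arXiv:0906.3567.

[KV] V. Kaimanovich, A. Vershik, Random walks on discrete groups: boundary and entropy, *Ann. Probab.* 11 (1983).

[N] F. Nobili, Minimality of one invariant lamination for partially hyperbolic attractors, *Nonlinearity* 28 (2015).

[V] D. Volk, Persistent massive attractors of smooth maps, arXiv:1108.5330.
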